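\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Intersecting planes as tangent flows]{Intersecting planes as tangent flows of the Lagrangian mean curvature flow}
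\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a zero Maslov Lagrangian mean curvature flow in a compact Calabi--Yau manifold of any dimension. We prove that a tangent flow at the first singular time which consists of two distinct multiplicity one planes is unique. The planes may meet along a subspace of any dimension, and the flow need not be rational. The same holds for any number of planes, provided that those with a common Lagrangian angle intersect in the pattern of a forest, or only in pairs along lines. We also obtain a rate of convergence.
\end{abstract}

\maketitle

\section{Introduction}

The programme of Thomas--Yau~\cite{TY} and Joyce~\cite{Joyce} aims to decompose a graded Lagrangian in a Calabi--Yau manifold into special Lagrangians by running the mean curvature flow. Neves showed that this flow does form singularities~\cite{Neves13}, and that its tangent flows are unions of special Lagrangian cones~\cite{Neves07}. These cones are singular, so the uniqueness theorems for smooth tangent flows~\cite{Schulze,CM,CS} do not apply to them.

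Lotay--Schulze--Sz\'ekelyhidi~\cite[Theorem 1.1]{LSS} proved uniqueness for rational flows of surfaces, when one tangent flow is a pair of transverse planes. Li--Sz\'ekelyhidi~\cite{LS} studied exact flows in $\CC^n$. They proved uniqueness for special Lagrangian unions of pairwise transverse planes if $n=2$, and for integrable cones with smooth connected link in general. Chang--Qiu--Zhang~\cite{CQZ} treated two transverse planes with different angles, for rational flows in $\CC^n$. All of these cones have an isolated singularity. Planes that meet along a line are also expected to be basic singularity models, see~\cite{Joyce,LSS,Sz}. Our first result removes the assumptions of transversality, rationality and dimension two from the theorem of~\cite{LSS}. Lagrangians are allowed to be immersed, and tangent flows are considered for negative times.

\begin{thm}\label{thm:two}
Let $X$ be a compact Calabi--Yau manifold of complex dimension $n\geq2$, and let $L_t\subset X$, $t\in[0,T)$, be a closed zero Maslov Lagrangian mean curvature flow. Suppose that one tangent flow at $(\bx_T,T)$ is the union of two distinct multiplicity one planes. Then it is the only tangent flow at $(\bx_T,T)$.
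\end{thm}

This is a special case of a result about arrangements of planes. A \emph{graded plane} $(\Pi,\theta)$ is an oriented Lagrangian subspace $\Pi\subset\CC^n$ together with a real lift $\theta$ of its Lagrangian angle. Given a finite set $\cP=\{(\Pi_a,\theta_a)\}_{a=1}^q$ of graded planes, we form a graph with vertex set $\cP$ by joining $a\neq b$ whenever
\[
\theta_a=\theta_b\quad\text{and}\quad\Pi_a\cap\Pi_b\neq\{0\}.
\]

\begin{definition}
We call $\cP$ \emph{admissible} if each connected component of this graph satisfies one of the following conditions.
\begin{itemize}
\item[(T)] It is a tree.
\item[(L)] Adjacent planes in it meet in a line, and no line lies in three of its planes.
\end{itemize}
\end{definition}

Planes with different angles may intersect arbitrarily, and one plane may occur several times with different gradings. Every set of two graded planes is admissible, and so is every set of pairwise transverse ones. For $n=3$, admissibility just means that no three planes with the same angle share a line.

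To a graded Lagrangian $M$ we associate the measure $\mu_M=(\bx,\theta)_*\mathcal H^n$ on $\CC^n\times\RR$, and we let $\mu_\cP=\sum_a\mathcal H^n|_{\Pi_a}\otimes\delta_{\theta_a}$. Weak convergence of such measures is metrized by the distance $\dist_\rho$ defined in Section~\ref{sec:flow}.

\begin{thm}\label{thm:main}
Let $X,L_t$ be as in Theorem~\ref{thm:two}, and let $M_\tau$, $\tau=-\log(T-t)$, be the rescaled flow at a point $(\bx_T,T)$. Suppose that $\mu_{M_{\tau_k}}\to\mu_\cP$ along some sequence $\tau_k\to\infty$, where $\cP$ is admissible. Then for all large $\tau$,
\[
\dist_\rho(\mu_{M_\tau},\mu_\cP)\leq\frac{C}{\log\tau}.
\]
In particular the tangent flow is unique. The same holds for properly immersed flows in $\CC^n$ with bounded area ratios and bounded Lagrangian angle.
\end{thm}

The proof rests on a \L ojasiewicz inequality for a single time slice. Write $F(M)$ for the Gaussian area, $\bV=\bH+\bx^\perp/2$ for the velocity of the rescaled flow, and $\|\bV\|$ for its Gaussian $L^2$ norm.

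\begin{thm}\label{thm:loj}
Given an admissible $\cP$ with $q$ elements and $C_0>0$, there are $\delta,C>0$ with the following property. If $M\subset\CC^n$ is a graded Lagrangian satisfying \eqref{eq:bounds}, with $\dist_\rho(\mu_M,\mu_\cP)<\delta$ and $\|\bV\|\leq v$ for some $v\in(0,\delta)$, then
\[
|F(M)-q|\leq C\,v\,|\log v|^{-2}.
\]
\end{thm}

Tangent cones with non-isolated singularities have mostly been studied in the stationary case, beginning with Simon~\cite{Simon93}. For special Lagrangians, Collins--Li~\cite{CL} treated certain cylinders over cones with connected link. The work closest to ours is that of Li~\cite{Li} on special Lagrangian currents in $\CC^3$. He allows immersed links with double points, under an integrability assumption and a condition on the intersection graph, and this covers forests of planes. For flows, Fang--Han~\cite{FH} proved uniqueness for cylinders over certain strictly stable hypersurface cones.

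We do not prove uniqueness for all unions of planes. Repeated graded planes, three planes of the same angle through a line, and components containing both a cycle and an intersection of dimension at least two are left out. Our method shows that $M$ is extremely close to a union of planes, and this cannot hold in general. For example, the cone over a twisted cubic is special Lagrangian in $\CC^4$ after a hyperk\"ahler rotation, and it degenerates under $Sp(4,\CC)$ to three planes with a common real $2$-plane. We do not know whether the rate in Theorem~\ref{thm:main} is optimal.

\subsection{Outline}
We work in $\CC^n$ until Section~\ref{sec:compact}. We never write $M$ as a graph, and we need no classification of the necks that may join the planes.

In Section~\ref{sec:angle} we use that the drift Laplacian of the bounded function $\theta$ is the divergence of a vector field of size $v$. Truncation, in the manner of Boccardo--Gallou\"et~\cite{BG}, gives an almost linear bound for $\bH$ in $L^1$. This takes care of the vertex and of spatial infinity, and it separates planes with different angles. What remains is to estimate the area in one annulus with an error $O(v^{1+c})$. Treating a time slice as an almost minimal submanifold is an idea that also appears in~\cite{LS}.

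In Section~\ref{sec:distance} we choose the planes closest to $M$ in $L^1$, and attach a flux to each edge of the graph. These fluxes are the torques familiar from~\cite{KKS,HK}, and they are balanced at each vertex. Section~\ref{sec:axis} shows that the flux controls $M$ near the corresponding intersection. As in~\cite{CL}, we use the coordinates conjugate to the directions of the intersection.

The fluxes are estimated in Section~\ref{sec:flux}. On a tree, balancing forces them to be small. In case (L) we pair them with a deformation of the planes which dilates all the small angles between them at once, found by resolution of singularities. The related idea of combining flux balancing with the analyticity of Reeb chord actions is due to Li~\cite{Li}. A blow-up argument in Section~\ref{sec:unique} then gives Theorem~\ref{thm:loj}, and uniqueness follows as in~\cite{Simon83,Kurdyka}.

\section{Preliminaries}

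\subsection{Lagrangians in \texorpdfstring{$\CC^n$}{Cn}}
Let $M\subset\CC^n$ be a properly immersed Lagrangian without boundary, with a grading $\theta$. Thus $\Omega|_M=e^{i\theta}\rd A$ and $\bH=i\nabla\theta$. We always assume
\begin{equation}\label{eq:bounds}
|\theta|\leq C_0,\qquad|M\cap B_r(\bx)|\leq C_0r^n\quad\text{for all }\bx,r.
\end{equation}
Integrals and measures $|\cdot|$ are taken on $M$ unless indicated otherwise. We write $\nabla$ for the tangential derivative and $D$ for the Euclidean one. Set
\[
\rho=(4\pi)^{-n/2}e^{-|\bx|^2/4},\qquad F(M)=\int\rho,\qquad\|\bV\|^2=\int|\bV|^2\rho.
\]
For Lipschitz $X:M\to\CC^n$ with compact support, the first variation formula reads
\begin{equation}\label{eq:var}
\int\dv X=-\int\bH\cdot X,\qquad\int\big(\dv X-\tfrac12\bx\cdot X\big)\rho=-\int\bV\cdot X\,\rho.
\end{equation}
By \eqref{eq:bounds}, a cutoff argument extends the second formula to the noncompactly supported fields used below. We also use the Michael--Simon inequality~\cite{MS}: for Lipschitz $f\geq0$ with compact support,
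\begin{equation}\label{eq:MS}
\|f\|_{L^{n/(n-1)}}\leq C_n\int\big(|\nabla f|+|\bH|f\big).
\end{equation}

An orthonormal basis of a Lagrangian plane is a unitary basis of $\CC^n$. In unitary coordinates $z_j$ we therefore have
\begin{equation}\label{eq:divd}
\dv(z_1,\dots,z_d,0,\dots,0)=d.
\end{equation}
For a tangent field $Y$ let $\dv_\rho Y=\rho^{-1}\dv(\rho Y)$. If $\ell$ is a real linear function and $A\in\mathfrak u(n)$, then
\begin{equation}\label{eq:linear}
\dv_\rho\nabla\ell=\ell(\bV)-\tfrac12\ell,\qquad\dv_\rho(A\bx)^T=A\bx\cdot\bV,\qquad(A\bx)^T\cdot\bx=-A\bx\cdot\bx^\perp.
\end{equation}
Finally $-i\bV=\nabla\theta-\frac12(i\bx)^T$ and $\dv(i\bx)^T=\bH\cdot i\bx=\bx\cdot\nabla\theta$, so
\begin{equation}\label{eq:theta}
\dv_\rho\nabla\theta=\dv(-i\bV).
\end{equation}

\subsection{Lagrangian mean curvature flow}\label{sec:flow}
Define
\[
\dist_\rho(\mu,\nu)=\sup\Big\{\int\varphi\rho\,\rd(\mu-\nu):\|\varphi\|_{C^2(\CC^n\times\RR)}\leq1\Big\}.
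\]
Under \eqref{eq:bounds} this metrizes weak convergence. The rescaled flow $M_\tau=e^{\tau/2}(L_{T-e^{-\tau}}-\bx_T)$ has normal velocity $\bV$, and $\partial_\tau\theta=\dv_\rho\nabla\theta$. By \eqref{eq:theta},
\[
\frac{\rd}{\rd\tau}\int\varphi(\bx,\theta)\rho=\int\big(D_\bx\varphi\cdot\bV-\varphi|\bV|^2\big)\rho+\int i\bV\cdot\nabla(\rho\,\partial_\theta\varphi).
\]
The case $\varphi=1$ is Huisken's formula~\cite{Huisken}. Since $|\nabla\theta|\leq|\bV|+|\bx|/2$, we get
\begin{equation}\label{eq:evol}
\frac{\rd}{\rd\tau}F(M_\tau)=-\|\bV\|^2,\qquad\dist_\rho(\mu_{M_{\tau_1}},\mu_{M_{\tau_2}})\leq C\int_{\tau_1}^{\tau_2}\big(\|\bV\|+\|\bV\|^2\big)\rd\tau.
\end{equation}

By Neves~\cite[Theorem A]{Neves07}, any sequence $\tau_k\to\infty$ has a subsequence along which $\mu_{M_{\tau_k}}$ converges to a finite sum $\sum_j\|C_j\|\otimes\delta_{\bar\theta_j}$, where $C_j$ is an integral special Lagrangian cone of angle $\bar\theta_j$. Distinct Lagrangian planes whose angles agree modulo $\pi$ meet in codimension at least two. So if the tangent flow is a union of planes, then each $C_j$ is a sum of planes, by the constancy theorem. In the multiplicity one case the limit is therefore of the form $\mu_\cP$. In particular Theorem~\ref{thm:main} implies Theorem~\ref{thm:two}.

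\subsection{Set-up}
We prove Theorem~\ref{thm:loj} by contradiction. Consider sequences $M=M_k$ and $v=v_k>0$ with
\begin{equation}\label{eq:setup}
\mu_M\to\mu_\cP,\qquad\|\bV\|\leq v\to0.
\end{equation}
We omit the index $k$ and pass to subsequences freely. We write $a\lesssim b$ if $a\leq Cb$ for large $k$, where $C$ may depend on fixed cutoff functions and compact sets. We write
\[
a\lessapprox b\quad\text{if}\quad a\lesssim v^{-\beta}b\ \text{ for every }\beta>0.
\]
It suffices to show that $|F(M)-q|\lesssim v|\log v|^{-2}$ along a subsequence. Note that \eqref{eq:setup} is preserved if $v$ is replaced by a larger sequence tending to zero.

Given a smooth, compactly supported function $\zeta(\bx,\theta)\in[0,1]$, we write
\[
w=\zeta^{2n+2},\qquad w_1=\zeta^{2n},\qquad\text{so that }|\nabla w|\lesssim\sqrt{ww_1}\,(1+|\bV|).
\]

\begin{lemma}
Let $h$ be a Lipschitz function on $M$ supported in a fixed ball, with $|h|\lesssim1$. Let $\ell$ be a linear function of bounded norm, and let $s=(|z_1|^2+|z_2|^2+v)^{1/2}$ in any unitary coordinates. Then
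\begin{align}
\int h^2|\nabla\ell|^2&\lesssim\int(h^2+|\nabla h|^2)\ell^2+v^2,\label{eq:cacc}\\
\int h^2s^{-2}&\lessapprox\int(h^2+|\nabla h|^2)+v^2.\label{eq:hardy}
\end{align}
If $f$ is Lipschitz and $0\leq f\leq f_\infty$ on $\supp\zeta$, then $N(f)=\|wf^2\|_{L^{n/(n-1)}}$ satisfies
\begin{gather}
N(f)\lesssim\int wf|\nabla f|+\int w_1f^2+v^2f_\infty^2,\label{eq:sob}\\
\int w_1f^2\leq N(f)^{\frac n{n+1}}\Big(\int_{\zeta>0}f\Big)^{\frac2{n+1}}.\label{eq:interp}
\end{gather}
Consequently, uniformly for small $\lambda>0$,
\begin{equation}\label{eq:nash}
\int w_1f^2\lesssim\lambda\Big(\int wf|\nabla f|+v^2f_\infty^2\Big)+\lambda^{-n}\Big(\int_{\zeta>0}f\Big)^2.
\end{equation}
\end{lemma}
\begin{proof}
Testing the first equation in \eqref{eq:linear} with $h^2\ell$ gives \eqref{eq:cacc}. By \eqref{eq:divd} and $|\nabla s|\leq1$, the field $X=h^2s^{\beta-2}(z_1,z_2,0,\dots,0)$ gives
\[
\beta\int h^2s^{\beta-2}\leq\int\big(2|h||\nabla h|+h^2|\bH|\big)s^{\beta-1}
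\]
for $\beta\in(0,1)$. Now \eqref{eq:hardy} follows from the Cauchy--Schwarz inequality and $s\geq\sqrt v$. The inequalities \eqref{eq:sob}, \eqref{eq:interp} and \eqref{eq:nash} follow from \eqref{eq:MS}, H\"older's inequality and Young's inequality, respectively.
\end{proof}

\section{The Lagrangian angle}\label{sec:angle}

\subsection{First estimates}
\begin{lemma}
For every nondecreasing Lipschitz function $\Psi$ on $[-C_0,C_0]$,
\begin{equation}\label{eq:trunc}
\int\Psi'(\theta)|\nabla\theta|^2\rho\lesssim v^2\sup\Psi'+v\sup|\Psi|.
\end{equation}
In particular $\int(|\bH|^2+|\bx^\perp|^2)\rho\lesssim v$.
\end{lemma}
\begin{proof}
Testing \eqref{eq:theta} with $\Psi(\theta)\rho$ gives
\[
\int\Psi'|\nabla\theta|^2\rho\leq\int\big(\Psi'|\nabla\theta|+\tfrac12|\Psi||\bx|\big)|\bV|\rho,
\]
and we apply the Cauchy--Schwarz inequality. For the last claim take $\Psi(\theta)=\theta$.
\end{proof}

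\begin{lemma}\label{lem:negligible}
If $K\subset\CC^n\times\RR$ is compact and disjoint from $\supp\mu_\cP$, then
\[
\int_{(\bx,\theta)\in K}(1+|\bH|^2)\lesssim v^2.
\]
\end{lemma}
\begin{proof}
It is enough to show $\mu_M(K)<v^2$ for large $k$. Let $a_l$ be the $\mu_M$-measure of the closed $2^{-l}\delta$-neighbourhood of $K$, with $\delta$ so small that $a_0\to0$ as $k\to\infty$. If $\mu_M(K)\geq v^2$, then \eqref{eq:MS} applied to cutoff functions gives
\[
a_{l+1}^{(n-1)/n}\leq C2^l(a_l+v\sqrt{a_l})\leq2C2^la_l.
\]
For small $a_0$ this forces $a_l\to0$ as $l\to\infty$, a contradiction.
\end{proof}

We call such a part of $M$ \emph{negligible}.

\subsection{Sheets}
The following notion is our substitute for graphicality. Let $P\to\Pi_a$ be Lagrangian planes with angles $\theta_P\to\theta_a$. Choose convergent unitary coordinates $z=x+iu$ in which $P=\{u=0\}$, oriented by $\rd x=\rd x_1\wedge\dots\wedge\rd x_n$. Let $Z\subset\RR^n$ be the product of a disc in the $(x_1,x_2)$-plane and a cube, and let $r$ be the distance of $(x_1,x_2)$ from the centre of the disc.

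\begin{definition}
A \emph{sheet} over $Z$ is a Lipschitz function $\chi:M\cap\{x\in Z\}\to[0,1]$, vanishing where $|u|\geq1$ or $|\theta-\theta_a|\geq1$, such that $\int\chi\to|Z|$ and
\[
\fe:=|\{0<\chi<1\}|+\int\chi(|u|^2+|\nabla u|^2)+\int(|u|+r)|\nabla\chi|\to0.
\]
For a function $f$ on $M$ we define $\tilde f$ on $Z$ by $\int_Z\tilde f\varphi=\int_M\chi f\varphi(x)\,\rd x$ for all test functions $\varphi$.
\end{definition}

Thus $\tilde f$ is the signed sum of $\chi f$ over the fibres of $x$. By Stokes' theorem,
\begin{equation}\label{eq:push}
\partial_j\tilde f=x_*\big(\rd x_1\wedge\dots\wedge\rd(\chi f)\wedge\dots\wedge\rd x_n\big),
\end{equation}
with $\rd(\chi f)$ in the $j$th place. The condition on $\theta$ fixes the orientation, so on $\{\chi>0\}$ we have
\begin{equation}\label{eq:jac}
\rd x=(1+O(|\nabla u|^2))\,\rd A,\qquad|\theta-\theta_P|\lesssim|\nabla u|.
\end{equation}

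\begin{lemma}\label{lem:sheet}
Let $\chi$ be a sheet.
\begin{enumerate}
\item If $|f|\lesssim1$, then $\inf_{c\in\RR}\int_Z|\tilde f-c|\lesssim\fe+\int\chi|\nabla f|$.
\item If $|\varphi|\lesssim1$ on $Z$, then $\int\chi\varphi(x)=\int_Z\varphi+O(\fe)$.
\item There is a set $M^\circ\subset\{\chi=1\}$ with $|\{\chi>0\}\setminus M^\circ|\lesssim\fe$, on which $x$ is injective with Jacobian at least $1/2$, and on which $\tilde f\circ x=f$ for all $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\inf_c\int_Z|h-c|\lesssim\int_Zr|Dh|$ for $h\in BV(Z)$. Indeed, on each disc this holds with $c$ the mean of $h$ over the outer half of the disc, by radial integration and the Poincar\'e inequality on that annulus. One then applies the Poincar\'e inequality on the cube to this mean. Together with \eqref{eq:push}, this gives (1).

Call a point good if $\chi=1$ and $|\nabla u|<c_n$, for a small constant $c_n$. The other points of $\{\chi>0\}$ have measure $O(\fe)$. Let $N(x)$ count the good points in a fibre. By the area formula $\int_Z|N-\tilde1|\lesssim\fe$ and $\int_ZN\to|Z|$. By (1), $\int_Z|N-c|\lesssim\fe$ for some $c\to1$. As $N$ is an integer, $\int_Z|N-1|\lesssim\fe$. This and \eqref{eq:jac} give (2). For (3), take the good points that are the only point of $\{\chi>0\}$ in their fibre.
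\end{proof}

Consider a point of $\Pi_a\setminus\{0\}$ lying on no other plane of angle $\theta_a$. Over a small $Z$ around it we can take $\chi=\chi(u,\theta)$ to be a cutoff with small support which equals $1$ near $(0,\theta_a)$. We call this a \emph{regular sheet}. The set $\{0<\chi<1\}$ is negligible, and $\fe\to0$ by \eqref{eq:cacc} and \eqref{eq:setup}.

\subsection{Mean curvature and Gaussian area}
\begin{prop}\label{prop:H}
Let $\gamma=\frac1{4n}$ and $R^2=\gamma|\log v|$. Then
\[
\int(|\bH|+|\bx^\perp|)\rho\lesssim v|\log v|,\qquad\int_{B_R}(|\bH|^2+|\bx^\perp|^2)\rho\lessapprox v^{1+\gamma}.
\]
On every fixed ball we also have $\int|\bx^\perp|s^{-1}\lessapprox v$, with $s$ as in \eqref{eq:hardy}.
\end{prop}
\begin{proof}
For $0\leq f\lesssim1$, the field $X=f\bx(1+|\bx|^2)^{-1/2}$ in \eqref{eq:var} gives
\begin{equation}\label{eq:tail}
\int f\rho\lesssim\int_{B_{R_0}}f+\int|\nabla f|\rho+v,
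\end{equation}
with $R_0=R_0(n)$. Given $\delta>0$, choose finitely many regular sheets whose sets $M^\circ$ cover all of $M\cap B_{R_0}$ except for measure $\delta$. By Lemma~\ref{lem:negligible}, \eqref{eq:push} and the Poincar\'e inequality for $\tilde\theta$, each has a constant $c\in[-C_0,C_0]$ with
\[
\int_{M^\circ}|\theta-c|\lesssim I_1+v^2,\qquad I_1:=\int|\bH|\rho.
\]
Let $\Theta$ be the set of these constants, $f=\dist(\theta,\Theta)+v$, and $I=\int f\rho$. On the uncovered part of $B_{R_0}$ we use H\"older's inequality and \eqref{eq:MS}. Then \eqref{eq:tail} gives $I\leq C\delta^{1/n}I+C_\delta(I_1+v)$, so $I\lesssim I_1+v$ once $\delta$ is fixed and small.

Next, \eqref{eq:trunc} with $\Psi'=(\dist(\cdot,\Theta)+v)^{-1}$ gives
\begin{equation}\label{eq:logflux}
\int f^{-1}|\bH|^2\rho\lesssim v|\log v|.
\end{equation}
Hence $I_1^2\lesssim Iv|\log v|$, and so $I+I_1\lesssim v|\log v|$. As $\bx^\perp=2(\bV-\bH)$, the first estimate follows.

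For the second, the set $\{f\leq v^\gamma\}$ is handled by \eqref{eq:logflux}. By \eqref{eq:MS},
\[
\|f\|_{L^{n/(n-1)}(B_R)}\lesssim e^{R^2}(I+I_1)\lessapprox v^{1-\gamma}.
\]
Thus $|B_R\cap\{f>v^\gamma\}|\lessapprox v^{(1-2\gamma)n/(n-1)}\leq v^{1+\gamma}$, and on this set we use $|\bH|\leq|\bV|+R$.

Finally, \eqref{eq:hardy} applied to a cutoff times $\sqrt f$ gives $\int fs^{-2}\lessapprox v$ on fixed balls. In particular $\int s^{-2}\lessapprox1$. By \eqref{eq:logflux} and the Cauchy--Schwarz inequality, $\int(|\bH|+|\bV|)s^{-1}\lessapprox v$.
\end{proof}

Fix a smooth radial function $\varphi_0$, supported in $\{1<|\bx|<2\}$, with $\int_{\RR^n}\varphi_0=1$.

\begin{prop}\label{prop:annulus}
We have $|F(M)-\int\varphi_0|\lesssim v|\log v|^{-2}$.
\end{prop}
\begin{proof}
Write $r=|\bx|$ and $G(r)=r^{-n}\rho(r)^{-1}\int_0^r(\rho-\varphi_0)(t)\,t^{n-1}\rd t$. Then
\[
nG+rG'-\tfrac12r^2G=1-\varphi_0/\rho.
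\]
The function $G$ is smooth in $r^2$, and for $r>2$,
\[
G=-\frac2{r^2}\int_0^\infty\Big(1+\frac{4t}{r^2}\Big)^{n/2-1}e^{-t}\,\rd t.
\]
So $G^2+|G'|/r\lesssim(1+r)^{-4}$. With $X=G\bx$, \eqref{eq:var} becomes
\[
F(M)-\int\varphi_0=\int\Big(\frac{G'}r|\bx^\perp|^2-G\,\bV\cdot\bx^\perp\Big)\rho.
\]
This is bounded by $Cv^2+C\int(1+r)^{-4}|\bx^\perp|^2\rho$. The ball $B_R$ of Proposition~\ref{prop:H} contributes $O(v^{1+\gamma/2})$, and its complement contributes $O(vR^{-4})$.
\end{proof}

\section{Distance to planes}\label{sec:distance}

\subsection{The closest planes}
Fix a connected component $\cC$ of the graph, with common angle $\theta_0$. Choose a smooth $\psi(\bx,\theta)\in[0,1]$ on $(\CC^n\setminus\{0\})\times\RR$, homogeneous of degree zero in $\bx$, which is $1$ near the graded planes in $\cC$ and $0$ near the others. Let $(P_a)_{a\in\cC}$ be Lagrangian subspaces minimizing
\[
\cD=\int_{1<|\bx|<2}\psi\,d_P,\qquad d_P=\dist\Big(\bx,\bigcup_aP_a\Big).
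\]
Their angles need not agree. By \eqref{eq:setup} we have $\cD\to0$, and $P_a\to\Pi_a$ after relabelling. Neither $\cD$ nor $P_a$ depends on $v$.

\begin{lemma}\label{lem:homog}
Let $f\geq0$ be homogeneous of degree $l\in\{1,2\}$ on $\CC^n$, with locally uniform Lipschitz bounds. For any two annuli $U,U'\Subset\CC^n\setminus\{0\}$ centred at $0$,
\[
\int_U\psi f\lesssim\int_{U'}\psi f+v|\log v|.
\]
\end{lemma}
\begin{proof}
Choose radial bump functions $\varphi_1\geq\one_U$ and $\varphi_2$, the latter supported in $U'$, with $\int_0^\infty(\varphi_1-\varphi_2)r^{n+l-1}\rd r=0$. Then $(n+l)\varphi+r\varphi'=\varphi_1-\varphi_2$ has a solution with compact support in $(0,\infty)$. We have
\[
\dv(\varphi\psi f\bx)=(\varphi_1-\varphi_2)\psi f+O(|\bx^\perp|+|\bH|),
\]
so the claim follows from \eqref{eq:var} and Proposition~\ref{prop:H}.
\end{proof}

From now on $\eps$ denotes a sequence with
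\begin{equation}\label{eq:eps}
\cD\leq\eps=v^{p+o(1)}\quad\text{for some }p\in[\tfrac12,1).
\end{equation}
Its existence will be shown in Section~\ref{sec:unique}. We have $v|\log v|=o(\eps)$ and $\eps^2\lessapprox v$, and $\int\psi d_P\lesssim\eps$ on every annulus.

\begin{lemma}\label{lem:regular}
Every regular sheet over one of the planes $P_a$ has $\fe\lesssim\eps^2$.
\end{lemma}
\begin{proof}
Take $\zeta$ equal to $1$ on the sheet, with slightly larger support, on which $\psi=1$ and $|u|=d_P$. By \eqref{eq:cacc}, $\int w|\nabla u|^2\lesssim\int w_1|u|^2+v^2$. Now apply \eqref{eq:nash} to $|u|$ with a small fixed $\lambda$.
\end{proof}

\subsection{Fluxes}
For each edge $e$ of $\cC$ label its ends by $+$ and $-$, and call $\Pi_+\cap\Pi_-$ its \emph{axis}. By admissibility, an axis meets no third plane of $\cC$ away from $0$. Choose a smooth cutoff $\zeta_e(\bx,\theta)$, homogeneous of degree zero in $\bx$ and independent of $\theta$ near $\theta_0$, which is $1$ near $(\Pi_+\cap\Pi_-\setminus\{0\})\times\{\theta_0\}$. We take the supports disjoint, contained in $\{\psi=1\}$, and so small that on each of them the nearest of the planes $P_a$ is $P_+$ or $P_-$. Let $\zeta_0(|\bx|)$ be a cutoff supported in an annulus and equal to $1$ on $\{\frac12\leq|\bx|\leq3\}$. Put $w_e=\zeta_e^{2n+2}$ and $w_0=\zeta_0^{2n+2}$.

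For $A\in\mathfrak u(n)$ and a bounded Lipschitz function $h$ on $M$, \eqref{eq:linear} and Proposition~\ref{prop:H} give
\begin{equation}\label{eq:conserve}
\Big|\int w_0(A\bx)^T\cdot\nabla h\,\rho\Big|\lesssim|A|\,v|\log v|\sup|h|.
\end{equation}

\begin{definition}
Let $M_e^\pm$ be the part of $M$ that is closer to $\Pi_\pm$ than to $\Pi_\mp$. The \emph{flux} through $e$ is $\Phi_e=\Phi_e^+$, where
\[
\Phi_e^\pm(A)=-\int_{M_e^\pm}w_0(A\bx)^T\cdot\nabla w_e\,\rho.
\]
\end{definition}

Up to a negligible set, these integrals take place on regular sheets.

\begin{lemma}\label{lem:balance}
Given $A^a\in\mathfrak u(n)$ for $a\in\cC$, write $A_e^\pm$ for the elements at the two ends of $e$. Then
\[
\Big|\sum_e\Phi_e(A_e^+-A_e^-)\Big|\lesssim v|\log v|\max_a|A^a|.
\]
\end{lemma}
\begin{proof}
Taking $h=w_e$ in \eqref{eq:conserve} gives
\begin{equation}\label{eq:opposite}
\Phi_e^+(A)+\Phi_e^-(A)=O(|A|\,v|\log v|).
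\end{equation}
Next take a smooth $h(\bx,\theta)$ equal to $1-\sum_ew_e$ near $\Pi_a\times\{\theta_0\}$ and to $0$ near the other graded planes. This shows that the fluxes $\Phi_e^\pm(A^a)$ on the side of $a$, summed over the edges at $a$, add up to $O(|A^a|v|\log v|)$. Now sum over $a$.
\end{proof}

\section{Estimates near an axis}\label{sec:axis}

In this section we fix an edge $e$, so $n\geq3$. We set $\zeta=\zeta_0\zeta_e$, so that $w=w_0w_e$. All statements concern the support of $\zeta$.

\subsection{Separating the two planes}
There are unitary coordinates $z_j=x_j+iy_j$ in which
\[
P_\pm=\{u^\pm=0\},\qquad u_j^\pm=y_j\mp\sigma_jx_j,\qquad1\geq|\sigma_1|\geq\dots\geq|\sigma_n|.
\]
We may assume that the coordinates and the $\sigma_j$ converge. The limit of $\sigma_j$ is nonzero exactly for $j\leq d$, where $2\leq d\leq n-1$. Along a subsequence there are $d'\geq d$ and $c\in(0,\frac25)$ such that
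\[
\Lambda:=|\sigma_{d'}|^{-1}\lessapprox1,\qquad|\sigma_j|\leq v^c\ \text{ for }j>d'.
\]
These choices do not depend on $\eps$. If $d'=d$, then $\Lambda\lesssim1$. Let $A_j\in\mathfrak u(n)$ be the generator of the rotations of $z_j$, and let
\[
J_j=(A_j\bx)^T=x_j\nabla y_j-y_j\nabla x_j.
\]

Fix $\kappa\in(0,\frac1{10}]$ and define weights
\[
m_0=\eps^{1-\kappa},\qquad m_j=1\ \ (1\leq j\leq d'),\qquad m_j=\max(|\sigma_j|,m_0)\ \ (j>d').
\]
Then $m_j\leq\alpha:=v^c$ for $j>d'$. Put
\[
S^2=\sum_{j=1}^nm_j|z_j|^2,\qquad g_\pm^2=\sum_{j=1}^n\frac{(u_j^\pm)^2}{m_j},\qquad g=\min(g_+,g_-).
\]
We have $|DS|\leq1$, $s\lesssim S$ and $d_P\leq g\lesssim d_P/\sqrt{m_n}$. Since $\sigma_j^2/m_j\geq m_j-m_0$ for $j>d'$,
\begin{equation}\label{eq:separate}
g_+^2+g_-^2\geq2\Lambda^{-2}(S^2-m_0|\bx|^2).
\end{equation}
Let $\eta$ be a smooth cutoff, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define
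\begin{gather*}
\chi_\pm=\eta(\Lambda g_\pm/S),\qquad\chi=\chi_+-\chi_-,\\
\cB_0=\{S^2<2m_0|\bx|^2,\ 4\Lambda g\leq S\},\qquad\cB=\cB_0\cup\{4\Lambda g>S\}.
\end{gather*}
By \eqref{eq:separate}, outside $\cB$ we have $(\chi_\pm,\chi_\mp)=(1,0)$ for the sign with $g=g_\pm$.

The set $\cB_0$ lies within distance $C\sqrt{m_0}$ of two boxes in $P_\pm$ with sides $C\sqrt{m_0/m_j}$. Covering it by balls of radius $\sqrt{m_0}$ and using \eqref{eq:bounds}, we get
\begin{equation}\label{eq:core}
|\cB_0|\lesssim m_0\sqrt{m_0/m_3}.
\end{equation}
Moreover $\cB_0$ is empty if $m_n\geq2m_0$.

On a regular sheet over $P_\pm$ we have $S\gtrsim1$, so there $(\chi_\pm,\chi_\mp)\neq(1,0)$ implies $|u^\pm|\gtrsim\sqrt{m_n}/\Lambda$. By Lemma~\ref{lem:regular},
\begin{equation}\label{eq:wrong}
|\{(\chi_\pm,\chi_\mp)\neq(1,0)\}|\lesssim\Lambda^2\eps^2/m_n\quad\text{on regular sheets over }P_\pm.
\end{equation}
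Applying \eqref{eq:conserve} with $h=w_e\chi$, and then \eqref{eq:opposite}, we obtain
\begin{equation}\label{eq:fluxchi}
\int w(A\bx)^T\cdot\nabla\chi\,\rho=2\Phi_e(A)+|A|\,O\big(v|\log v|+\Lambda^2\eps^2/m_n\big).
\end{equation}

For $j>d'$ define
\[
\ell_j=y_j-\sigma_j\chi x_j,\qquad\xi_j=\nabla y_j-\sigma_j\chi\nabla x_j,\qquad\fk=\sum_{j>d'}\frac{|\xi_j|^2}{m_j}.
\]
Then $\nabla\ell_j=\xi_j-\sigma_jx_j\nabla\chi$ and $J_j=x_j\xi_j-\ell_j\nabla x_j$. The definitions give the pointwise bounds
\begin{equation}\label{eq:pointwise}
\begin{gathered}
S\one_\cB\lesssim\Lambda g+\sqrt{m_0}\,\one_{\cB_0},\qquad|\ell_j|\lesssim\sqrt{m_j}\,(g+S\one_\cB),\\
|\nabla u_j^\pm-\xi_j|\lesssim|\sigma_j|\one_{\chi\neq\pm1},\qquad|\nabla g_\pm|\lesssim1+\sqrt\fk,\\
S|\nabla\chi_\pm|\lesssim\Lambda(1+\sqrt\fk)\one_\cB,\qquad|u^\pm|\leq g_\pm\leq S\ \text{ on }\supp\chi_\pm.
\end{gathered}
\end{equation}
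Let $\bx'=(z_1,\dots,z_{d'},0,\dots,0)$, so that $|\bx'|\leq S$. Multiplication by $i$ exchanges tangent and normal spaces, so
\begin{equation}\label{eq:xperp}
|\bx'^\perp|\leq|\bx^\perp|+\sum_{j>d'}|J_j|\leq|\bx^\perp|+\sum_{j>d'}\big(|x_j||\xi_j|+|\ell_j|\big).
\end{equation}

\subsection{Energy and flux}
The next lemma is the key step. It shows that $\sigma_j\Phi_e(A_j)$ is essentially an energy.

\begin{lemma}\label{lem:energy}
For $j>d'$ we have
\[
\frac12\int w|\xi_j|^2\rho\leq2\sigma_j\Phi_e(A_j)+C\int w_1\ell_j^2+CR_j,
\]
where
\[
R_j=v^2+|\sigma_j|\Big(v|\log v|+\frac{\Lambda^2\eps^2}{m_n}+\int w|\ell_j||\nabla\chi|\Big).
\]
\end{lemma}
\begin{proof}
We drop the index $j$. By \eqref{eq:linear},
\[
\dv_\rho\xi=-\tfrac12\ell-\sigma\nabla\chi\cdot\nabla x+O(|\bV|).
\]
Also $|\xi|^2=\xi\cdot\nabla\ell+\sigma(J+\ell\nabla x)\cdot\nabla\chi$. Integrating the first term by parts,
\begin{align*}
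\int w|\xi|^2\rho={}&\sigma\int wJ\cdot\nabla\chi\,\rho+2\sigma\int w\ell\,\nabla\chi\cdot\nabla x\,\rho\\
&-\int\ell\,\xi\cdot\nabla w\,\rho+\int w\big(\tfrac12\ell^2+O(|\ell||\bV|)\big)\rho.
\end{align*}
Use \eqref{eq:fluxchi} for the first integral, and the Cauchy--Schwarz inequality in the second line.
\end{proof}

\begin{prop}\label{prop:axis}
Let
\[
E=\frac{\eps^2}{m_n}+v+|\cB_0|+\sum_{j>d'}\frac{|\sigma_j\Phi_e(A_j)|}{m_j}.
\]
Then
\[
\int w\big(\one_\cB+\fk+S^2|\nabla\chi_\pm|^2+\chi_\pm^2|\nabla u^\pm|^2\big)+\int w_1\big(g^2+\chi_\pm^2|u^\pm|^2\big)+N(g)\lessapprox E.
\]
\end{prop}
\begin{proof}
Write $b=\int_\cB w$, $\mathcal K=\int w\fk$ and $Y=\int w_1g^2$.

We first estimate $b$. Let $t=\min(g/S,1)$ and $\beta\in(0,1)$. Where $g\geq S$, \eqref{eq:divd} gives $\dv(S^\beta\bx')\geq\beta S^\beta$. Now consider the set where $g=g_\pm<S$. For $j\leq d'$ we have $\bx'\cdot\nabla u_j^\pm=u_j^\pm+O(|\bx'^\perp|)$. For $j>d'$ we use $|\bx'|\leq S$ and \eqref{eq:pointwise}. With \eqref{eq:xperp} this gives
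\begin{align*}
\bx'\cdot\nabla g^2&\geq-Cg\big(|\bx'^\perp|+S\sqrt\fk+S\sqrt\alpha\,\one_\cB\big)\\
&\geq-CS^2t\big(|\bx^\perp|/S+\sqrt\fk+\sqrt\alpha\,(t+\one_\cB)\big).
\end{align*}
Also $\dv(S^{\beta-2}\bx')\geq\beta S^{\beta-2}$, since $d'\geq2$. So almost everywhere
\[
\dv(t^2S^\beta\bx')\geq\tfrac\beta2t^2S^\beta-C_\beta\big(|\bx^\perp|/S+\fk+\alpha\one_\cB\big).
\]
Apply \eqref{eq:var} to $X=wt^2S^\beta\bx'$. The term involving $\nabla w$ is at most $\frac\beta4wt^2S^\beta+C_\beta(w_1g^2+|\bV|)$. The terms involving $\bH$ and $\bx^\perp$ are bounded by Proposition~\ref{prop:H}. Since $S\gtrsim\sqrt v$ and $\beta$ is arbitrary, $\int wt^2\lessapprox\mathcal K+\alpha b+Y+v$. As $b\lesssim\Lambda^2\int wt^2+|\cB_0|$ and $\alpha=v^c$, we conclude that
\[
b\lessapprox\mathcal K+Y+E.
\]

Next, \eqref{eq:pointwise} gives
\begin{equation}\label{eq:cross}
\int w|\ell_j||\nabla\chi|\lesssim\Lambda\sqrt{m_j}\,(b+\mathcal K),\qquad\frac1{m_j}\int w_1\ell_j^2\lesssim\Lambda^2Y+|\cB_0|.
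\end{equation}
Dividing Lemma~\ref{lem:energy} by $m_j$ and summing, we get $\mathcal K\lessapprox Y+E+\sqrt\alpha\,(b+\mathcal K)$. Therefore
\[
b+\mathcal K\lessapprox Y+E.
\]
By \eqref{eq:pointwise}, the same bound holds for $\int wS^2|\nabla\chi_\pm|^2$ and $\int w_1\chi_\pm^2|u^\pm|^2$. By \eqref{eq:cacc} with $h=\sqrt w\,\chi_\pm$, it holds for $\int w\chi_\pm^2|\nabla u^\pm|^2$. Since
\[
|\nabla g|^2\lesssim\one_\cB+\fk+\sum_\pm\chi_\pm^2|\nabla u^\pm|^2,
\]
it holds for $\int w|\nabla g|^2$ as well. Finally $g\lesssim m_n^{-1/2}$ and $\int_{\zeta>0}g\lesssim\eps/\sqrt{m_n}$. So \eqref{eq:nash}, with $\lambda$ an arbitrarily small power of $v$, gives $Y\lessapprox E$. The bound on $N(g)$ then follows from \eqref{eq:sob}.
\end{proof}

When the small weights are all equal, we can avoid the loss of $v^{-\beta}$.

\begin{lemma}\label{lem:sharp}
Suppose that $d'=d$, $\kappa=\frac1{10}$, $m_{d+1}=m_n$ and $|\sigma_{d+1}|v|\log v|\lesssim\eps^2$. Then
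\[
K_e:=\sum_{j>d}\int\big(w|\xi_j|^2+w_1\ell_j^2\big)
\]
satisfies
\[
C^{-1}K_e\leq\sum_{j>d}\sigma_j\Phi_e(A_j)+C\eps^2+o(1)\sum_{j>d}|\sigma_j\Phi_e(A_j)|.
\]
\end{lemma}
\begin{proof}
Here $\Lambda\lesssim1$ and $|\sigma_j|\leq m_n\leq v^c$ for $j>d$. By \eqref{eq:cross} and Proposition~\ref{prop:axis}, $\int w|\ell_j||\nabla\chi|\lessapprox\sqrt{m_n}\,E$. Also $m_n^{3/2}|\cB_0|\lesssim m_0^{5/2}=\eps^{9/4}$. Hence
\[
R_j\leq C\eps^2+o(1)\sum_{l>d}|\sigma_l\Phi_e(A_l)|.
\]
By \eqref{eq:pointwise}, $|\ell_j|\lesssim d_P+m_0\one_{\cB_0}$, so $\int_{\zeta>0}|\ell_j|\lesssim\eps$. Thus \eqref{eq:nash} gives
\[
\int w_1\ell_j^2\lesssim\lambda(K_e+R_j)+\lambda^{-n}\eps^2.
\]
Combine this with Lemma~\ref{lem:energy}, taking $\lambda$ small and fixed.
\end{proof}

\section{Flux estimates}\label{sec:flux}

\begin{prop}\label{prop:flux}
Suppose that $\cC$ is of type \textup{(T)}, or that it is of type \textup{(L)} and $2p<1+c_1$. Here $c_1>0$ depends only on a suitable subsequence of $(P_a)$ and $v$. Then for each edge $e$ and each $j>d'$,
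\begin{equation}\tag{$*$}\label{eq:star}
|\sigma_j\Phi_e(A_j)|\lesssim\eps^2+|\sigma_j|\,v|\log v|.
\end{equation}
In case \textup{(L)} we also have $K_e\lesssim\eps^2$ for each edge with $d'=n-1$.
\end{prop}

If $\cC$ is a tree, then removing $e$ splits it into two parts. Apply Lemma~\ref{lem:balance} with $A^a=A_j$ on one part and $A^a=0$ on the other. This gives $|\Phi_e(A_j)|\lesssim v|\log v|$, and so \eqref{eq:star}.

For the rest of the section we assume (L) and take $\kappa=\frac1{10}$. Every edge has $d=n-1$. If $d'=n$, then $m_n=1$ and $E\lessapprox v$, so \eqref{eq:fluxchi} and Proposition~\ref{prop:axis} give
\begin{equation}\label{eq:inactive}
|\Phi_e(A)|\lessapprox|A|v\quad\text{for all }A\in\mathfrak u(n).
\end{equation}
We call the other edges, with $d'=n-1$, \emph{active}. Write $\Delta_e=\theta_{P_+}-\theta_{P_-}$.

\subsection{The direction of the flux}
\begin{lemma}\label{lem:direction}
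For an active edge and $B\in\mathfrak u(n)$,
\begin{equation}\label{eq:direction}
\Big|\Phi_e(B)-\frac{\operatorname{Im}(nB_{nn}-\operatorname{tr}B)}{n-1}\,\Phi_e(A_n)\Big|\lessapprox|B|(v+K_e).
\end{equation}
Moreover
\begin{equation}\label{eq:Delta}
|\Delta_e\Phi_e(A_n)|\lesssim o(K_e)+v^{1+\gamma/2}+|\Delta_e|v|\log v|+\eps^2.
\end{equation}
\end{lemma}
\begin{proof}
Write $\sigma_j=\tan(\vartheta_j/2)$ with $|\vartheta_j|\leq\pi/2$, so that $P_\pm=\operatorname{diag}(e^{\pm i\vartheta_j/2})\RR^n$. Subtracting the indicated multiple of $A_n$ from $B$ leaves a multiple of $i\,\mathrm{Id}$, an element of $\mathfrak{su}(n-1)$, and off-diagonal entries in the last row and column. For $j<n$, the algebra $\mathfrak{so}(P_\pm)\subset\mathfrak u(n)$ has a generator with $(j,n)$ entry $e^{\pm i(\vartheta_j-\vartheta_n)/2}$. These two numbers are uniformly independent over $\RR$. So for \eqref{eq:direction} it suffices to bound $\Phi_e(A)$, for $|A|\lesssim1$, in three cases.

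\smallskip
\noindent\textbf{(a)} $A=i\,\mathrm{Id}$. Then $|(A\bx)^T|=|\bx^\perp|$, and $|\Phi_e(A)|\lessapprox v$ by Proposition~\ref{prop:H}.

\smallskip
\noindent\textbf{(b)} $A\in\mathfrak{so}(P_\pm)$. By \eqref{eq:opposite} it is enough to bound $\Phi_e^\pm(A)$. Let $\pi$ be the orthogonal projection to $P_\pm$, which commutes with $A$. Near $\Pi_\pm\times\{\theta_0\}$, the functions $w_e$ and $w_e(\pi\bx,\theta_0)$ differ only on regular sheets. By \eqref{eq:conserve} we may replace the first by the second, at a cost of $O(v|\log v|)$. The integrand then equals the function $w_0\rho\,A\bx\cdot Dw_e$ evaluated at $\pi\bx$, up to $O(|u|^2+|\nabla u|^2)$. This function has integral zero over $P_\pm$, as $w_0\rho$ is radial. Lemmas~\ref{lem:sheet} and~\ref{lem:regular} give $|\Phi_e(A)|\lesssim\eps^2+v|\log v|\lessapprox v$.

\smallskip
\noindent\textbf{(c)} $A\in\mathfrak{su}(n-1)$. Let $f_\pm=|(u_1^\pm,\dots,u_{n-1}^\pm)|$ and $f=\min f_\pm$. We claim that
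\begin{equation}\label{eq:f2}
\int w_1f^2\lessapprox K_e+v.
\end{equation}
We have $\dv(f^2\bx')\geq(n+1)f^2-Cf|\bx'^\perp|$. So \eqref{eq:var} and \eqref{eq:xperp} give
\[
\int wf^2\lesssim K_e+v|\log v|+\int w_1f^2|\bx'|.
\]
By Lemma~\ref{lem:regular}, the last integral is at most $\lambda\int w_1f^2+C_\lambda\eps^2$ for any fixed $\lambda>0$. By Lemmas~\ref{lem:homog} and~\ref{lem:regular}, $\int w_1f^2\lesssim\int wf^2+\eps^2+v|\log v|$. Taking $\lambda$ small proves \eqref{eq:f2}.

Now let $\chi'=\eta(\Lambda f_+/|\bx'|)-\eta(\Lambda f_-/|\bx'|)$. Then $|\bx'||\nabla\chi'|\lesssim1$, and $|\bx'|\lesssim f$ on the support of $\nabla\chi'$. As in \eqref{eq:fluxchi},
\[
2\Phi_e(A)=\int w(A\bx)^T\cdot\nabla\chi'\,\rho+O(v|\log v|+\eps^2).
\]
The singularity of $\chi'$ causes no trouble here or below. One replaces $|\bx'|$ by $|\bx'|+\delta$ and lets $\delta\to0$, using that $|A\bx|\lesssim|\bx'|$ and that $\{\bx'=0\}$ is null in $M$ by \eqref{eq:divd}.

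By linearity, and after a unitary change of $z_1,\dots,z_{n-1}$, we may assume $A=\operatorname{diag}(i,-i,0,\dots,0)$. Then $\iota_{A\bx}\Omega=\rd\varpi$, where $\varpi$ is a unit multiple of $z_1z_2\,\rd z_3\wedge\dots\wedge\rd z_n$. On $M$ we have $\operatorname{Re}(e^{-i\theta}\iota_{A\bx}\Omega)=\iota_{(A\bx)^T}\rd A$. By Stokes' theorem,
\[
\int w(A\bx)^T\cdot\nabla\chi'\,\rho=\pm\operatorname{Re}\int\rd(w_0\rho\,w_e\,e^{-i\theta})\wedge\rd\chi'\wedge\varpi.
\]
The derivatives of $w_e$ and $e^{-i\theta}$ contribute $O(\eps^2+v|\log v|)$. The derivative of $w_0\rho$ is a multiple of $\rd|\bx|^2$. On $M$,
\[
\big|\rd|\bx|^2\wedge\rd z_n\big|\lesssim|\bx'|+|\rd x_n\wedge\rd y_n|\lesssim|\bx'|+|\xi_n|.
\]
This term is therefore bounded by $C\int\sqrt{ww_1}\,f(f+|\xi_n|)\lessapprox K_e+v$. This proves \eqref{eq:direction}.

\smallskip
For \eqref{eq:Delta}, let $\Psi(\theta)$ be the truncation of $\theta-\theta_{P_-}$ to $[-|\Delta_e|,|\Delta_e|]$. Apply \eqref{eq:conserve} with $A=A_n$ and $h=w_e\Psi(\theta)$. On regular sheets $|J_n|\lesssim|u|+|\nabla u|$, because $J_n=x_n\nabla u_n^\pm-u_n^\pm\nabla x_n$. By \eqref{eq:jac}, $\Psi=\Delta_e+O(|\nabla u|)$ over $P_+$ and $\Psi=O(|\nabla u|)$ over $P_-$. Hence
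\[
|\Delta_e\Phi_e(A_n)|\lesssim\int w|J_n||\bH|+|\Delta_e|v|\log v|+\eps^2.
\]
Since $\int w|J_n|^2\lesssim K_e$ and $\int w|\bH|^2\lessapprox v^{1+\gamma}$, the claim follows.
\end{proof}

\subsection{Dilating the small angles}
\begin{lemma}\label{lem:dilate}
Let $h_1,\dots,h_N$ be real analytic near a point $o$ of a real analytic manifold, and let $o_k\to o$. Along a subsequence there are $c>0$, integers $N_l\geq0$ and tangent vectors $W$ at $o_k$ such that
\[
|W|\lesssim v^c,\qquad\rd h_l(W)=(N_l+o(1))\,h_l(o_k).
\]
Moreover $N_l\geq1$ whenever $|h_l(o_k)|$ is bounded by a positive power of $v$.
\end{lemma}
\begin{proof}
We may discard functions that vanish identically. By resolution of singularities~\cite[Corollary 4.9]{BM}, there is a proper surjective analytic map $\pi$ from a manifold onto a neighbourhood of $o$ such that, in suitable coordinates $t$ centred at any given point, each $h_l\circ\pi$ is a unit times a monomial. Lift $o_k$ to a convergent sequence and use such coordinates at its limit. Along a subsequence there is a set $I$ of indices with $|t_j|\leq v^c$ for $j\in I$ and $|t_j|=v^{o(1)}$ otherwise. Take $W=\pi_*\sum_{j\in I}t_j\partial_{t_j}$. Then $N_l$ is the total degree of the $l$th monomial in the variables $t_j$, $j\in I$.
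\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flux} in case \textup{(L)}]
If $P_\pm=U_\pm\RR^n$ with $U_\pm$ unitary, and $U=U_-^{-1}U_+$, then the $e^{2i\vartheta_j}$ are the eigenvalues of $UU^t$. The eigenvalue near $1$ is simple. So the small angle $\vartheta_e=\vartheta_n$, as well as $\Delta_e$, is an analytic function of the tuple $(P_a)$ near $(\Pi_a)$.

Apply Lemma~\ref{lem:dilate} to all these functions, and represent $W$ by elements $A^a\in\mathfrak u(n)$ with $|A^a|\lesssim v^c$. Decrease $c$ so that it also serves for every edge in Section~\ref{sec:axis}, and let $c_1=\frac12\min(c,\gamma)$. Then $v^{1+c_1}=o(\eps^2)$. For $B_e=A_e^+-A_e^-$, first order perturbation of the eigenvalue gives
\[
\rd\vartheta_e(W)=\operatorname{Im}(B_e)_{nn},\qquad\text{while}\qquad\rd\Delta_e(W)=\operatorname{Im}\operatorname{tr}B_e.
\]

For an active edge let $T_e=\sigma_n\Phi_e(A_n)$. We have $\rd\vartheta_e(W)=(2N_e+o(1))\sigma_n$ with $N_e\geq1$, and $|\rd\Delta_e(W)|\lesssim\min(|\Delta_e|,v^c)$. Lemma~\ref{lem:direction} therefore gives
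\[
\Phi_e(B_e)=\Big(\frac{2nN_e}{n-1}+o(1)\Big)T_e+O(\eps^2)+o(K_e).
\]
For the other edges $\Phi_e(B_e)=O(\eps^2)$ by \eqref{eq:inactive}. By Lemma~\ref{lem:balance}, $\sum_e\Phi_e(B_e)=O(\eps^2)$.

On the other hand, Lemma~\ref{lem:sharp} applies to each active edge. It shows that $T_e\geq-C\eps^2$ and $K_e\lesssim|T_e|+\eps^2$. So the terms of the sum cannot cancel, and $|T_e|+K_e\lesssim\eps^2$ for every active edge.
\end{proof}

\section{Uniqueness of tangent flows}\label{sec:unique}

\subsection{Improving the distance}
\begin{prop}\label{prop:blowup}
If \eqref{eq:star} holds for all edges of $\cC$, then $\cD=o(\eps)$ along a subsequence.
\end{prop}
\begin{proof}
Call an edge \emph{critical} if $|\sigma_3|\lessapprox\eps$. For such an edge $d=d'=2$, and we take $\kappa=\frac1{10}$. Then $m_j=m_0$ for $j\geq3$. Proposition~\ref{prop:axis} and Lemma~\ref{lem:sharp} give
\begin{equation}\label{eq:critical}
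\int_\cB w\lessapprox m_0,\qquad K_e\lesssim\eps^2.
\end{equation}
Along a subsequence, every other edge satisfies $|\sigma_3|\geq\eps^{1-4\kappa}$ for some $\kappa\in(0,\frac1{10}]$. For that $\kappa$, \eqref{eq:core} and \eqref{eq:star} give $E\lessapprox\eps^{1+\kappa/2}+v$. In particular any quantity that is $\lessapprox E$ is $o(\eps)$.

\smallskip
\noindent\textbf{Step 1.} \emph{There are sheets with $\fe=o(\eps)$ on which the integral of $|u|$ is $O(\eps)$.} Regular sheets have these properties. Near a point of a noncritical axis with $\frac12<|\bx|<3$ we use the sheets $\chi_\pm^2\chi_0(u,\theta)$ over $P_\pm$. Here $\chi_0$ is a cutoff with small support, and the coordinates are obtained by rotating each $z_j$, so that $r\leq S$. By Proposition~\ref{prop:axis}, \eqref{eq:pointwise} and \eqref{eq:wrong}, these are sheets with $\fe\lessapprox E$.

Where $|u^\pm|\leq|u^\mp|$ we have $|u^\pm|\lesssim d_P$. Elsewhere $s\lesssim|u^\pm|+\sqrt v$. With $h=\sqrt w\,\chi_\pm|u^\pm|$, the integral of $w\chi_\pm^2|u^\pm|$ over this second set is at most
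\[
C\int s^{-1}h\,(h+\sqrt v)\lessapprox E,
\]
by \eqref{eq:hardy}. This gives the bound on the integral of $|u|$.

\smallskip
\noindent\textbf{Step 2.} \emph{The limit is harmonic.} On each of these sheets we claim that
\[
\partial_j\tilde u_l-\partial_l\tilde u_j,\qquad\sum_j\partial_j\tilde u_j-c,\qquad x\cdot D\tilde u-\tilde u
\]
are measures of mass $O(\fe+v|\log v|)=o(\eps)$, for a suitable constant $c$. In each case we use \eqref{eq:push}, where the derivative of the cutoff contributes $O(\fe)$. The first claim follows by wedging $\sum\rd x_j\wedge\rd u_j=0$ with the remaining $\rd x$'s. For the second, $\operatorname{Im}\rd z=\sin(\theta-\theta_P)\rd A$ gives
\[
\sum_j\rd x_1\wedge\dots\wedge\rd u_j\wedge\dots\wedge\rd x_n=\sin(\theta-\theta_P)\,\rd x+O(|\nabla u|^2)\rd A,
\]
and we apply Lemma~\ref{lem:sheet}(1) to $\sin(\theta-\theta_P)$. The third holds because $\iota_\bx(\rd u_j\wedge\rd x)=O(|\bx^\perp|)$ on $M$.

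It follows that $\Delta\tilde u$ is the divergence of a measure of mass $o(\eps)$. Convolving with the gradient of the fundamental solution, we see that $\tilde u$ is within $o(\eps)$ in $L^1(Z)$ of a harmonic function. So a subsequence of $\tilde u/\eps$ converges in $L^1_{loc}(Z)$ to a harmonic $h$, with $Dh$ symmetric and $x\cdot Dh=h$. By Lemma~\ref{lem:sheet}(3), and the Cauchy--Schwarz inequality off $M^\circ$,
\begin{equation}\label{eq:L1}
\int|u-\eps h(x)|=o(\eps)\quad\text{on the sheet, over compact subsets of }Z.
\end{equation}
The local limits patch to a homogeneous map $h_a:\Pi_a\to\Pi_a^\perp$, harmonic away from $0$ and the critical axes.

\smallskip
\noindent\textbf{Step 3.} \emph{The limit is linear.} Consider $h=h_\pm$ near a point of a critical axis with $|\bx|=1$. For $j\geq3$ and a test function $\varphi$ supported nearby but off the axis, \eqref{eq:push}, \eqref{eq:pointwise} and \eqref{eq:wrong} give
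\[
\Big|\int\varphi\,D\tilde u_j\Big|\leq C\int_{\text{sheet}}w|\varphi(x)||\xi_j|+o(\eps)\leq C\sqrt{K_e}\,\|\varphi\|_{L^2}+o(\eps),
\]
with $C$ independent of $\varphi$. By \eqref{eq:critical}, $h_j$ has finite Dirichlet energy. The axis has codimension two, hence zero capacity, so $h_j$ extends harmonically across it. For $l=1,2$, symmetry and homogeneity give
\[
(x_1\partial_1+x_2\partial_2)h_l-h_l=-\sum_{j\geq3}x_j\partial_lh_j.
\]
The right side is bounded. Integrating towards the axis shows that $h_l$ is bounded, so it extends as well. Thus each $h_a$ is harmonic on $\Pi_a\setminus\{0\}$ and homogeneous of degree one. It is therefore a symmetric linear map.

\smallskip
\noindent\textbf{Step 4.} \emph{There is no concentration at a critical axis.} We show that for small fixed $\lambda$,
\begin{equation}\label{eq:tube}
\limsup\ \eps^{-1}\int_{|\bx'|<\lambda}w\,d_P\leq C\lambda,
\end{equation}
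with $C$ independent of $\lambda$. Let $f=\min_\pm|(u_1^\pm,u_2^\pm)|$, so that $f\lesssim d_P$. Outside $\cB$ we have $|\bx'|^2\geq S^2/2$, so the minimum is attained for the sign of $\chi$. Hence
\[
d_P\lesssim f+\sum_{j\geq3}|\ell_j|+|\sigma_3|\one_\cB.
\]
The last term has integral $o(\eps)$ by \eqref{eq:critical}. In the limit the tube $\{|\bx'|<2\lambda\}$ has measure $O(\lambda^2)$. So by \eqref{eq:critical} and \eqref{eq:xperp}, the integrals of $w|\ell_j|$, $w|\xi_j|$ and $w|\bx'^\perp|$ over it are $O(\lambda\eps)$.

To bound $f$, note that $\dv(f\bx')\geq3f-C|\bx'^\perp|$. The field $X=w\,\eta(|\bx'|/4\lambda)f\bx'$ then gives
\[
\int_{|\bx'|<\lambda}wf\lesssim\int_{|\bx'|<2\lambda}w|\bx'^\perp|+\int_{\lambda<|\bx'|<2\lambda}wf+\lambda\eps+v|\log v|.
\]
The second integral on the right is $O(\lambda^2\eps)$ for large $k$, by \eqref{eq:L1} and Step 3. This proves \eqref{eq:tube}.

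\smallskip
Let $P_a'$ be the graph of $\eps h_a$ over $P_a$. This is a Lagrangian subspace, and we use $(P_a')$ as a competitor in the definition of $\cD$. The sheets contribute $o(\eps)$ by \eqref{eq:L1}. The sets $\cB$ at noncritical axes contribute at most $C\int_\cB w(g+\eps)\lessapprox E$, and negligible sets contribute $O(v^2)$. The tubes around critical axes contribute $O(\lambda\eps)$. As $\lambda$ is arbitrary, $\cD=o(\eps)$.
\end{proof}

\subsection{The \L ojasiewicz inequality}
For an edge $e$ we now write $\bx_e=(z_1,\dots,z_d,0,\dots,0)$.

\begin{prop}\label{prop:final}
Along a subsequence there are $c>0$ and $\eps$ as in \eqref{eq:eps} such that $\eps^2\leq v^{1+c}$, and $\int w_0w_e|\bx_e^\perp|^2\lesssim v^{1+c}$ for each edge.
\end{prop}
\begin{proof}
We first note that
\begin{equation}\label{eq:simon}
\int w|\bx_e^\perp|^2\lesssim\sum_{j\leq d}\int w|J_j|^2\lesssim\int w_1d_P^2+v^2.
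\end{equation}
Indeed, for $j\leq d$ the planes $P_\pm$ project to two uniformly transverse lines in the $z_j$-plane. Choose $\Psi$ on the circle, uniformly bounded in $C^1$, which vanishes in the directions of these lines and has $\Psi'=1$ near them. Then $h=|z_j|^2\Psi(\arg z_j)$ satisfies $|h|\lesssim d_P$ and $\nabla h=\Psi'J_j+O(d_P)$. Where $\Psi'\neq1$ we have $|J_j|\leq|z_j|\lesssim d_P$. So $J_j\cdot\nabla h\geq\frac12|J_j|^2-Cd_P^2$. Integrating against $w\rho$ and using \eqref{eq:linear} gives \eqref{eq:simon}.

In case (T), fix $p\in(\frac12,1)$. If $\cD>v^p$ along a subsequence, replace $v$ by $\cD^{1/p}$ and take $\eps=\cD$. Propositions~\ref{prop:flux} and~\ref{prop:blowup} then give $\cD=o(\cD)$, which is absurd. So for the original $v$ we can take $\eps=v^p$. By \eqref{eq:star} and \eqref{eq:core}, $N(d_P)\leq N(g)\lessapprox\eps^{1-\kappa}$. Thus \eqref{eq:interp} gives
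\[
\int w_1d_P^2\lessapprox\eps^{\frac{(1-\kappa)n+2}{n+1}}.
\]
For $p$ close to $1$ and $\kappa$ small this is $O(v^{1+c})$, and we use \eqref{eq:simon}.

In case (L), suppose that no subsequence satisfies $\cD\leq v^{p}$ with a fixed $p>\frac12$. After replacing $v$ by $\max(v,\cD^2)$ we have $\cD=v^{1/2+o(1)}$, and $\eps=\cD$ gives the same contradiction. So for the original $v$ we can take $\eps=v^p$ along a subsequence, with $1<2p<1+c_1$. For an active edge, \eqref{eq:xperp} and Propositions~\ref{prop:H} and~\ref{prop:flux} give $\int w|\bx_e^\perp|^2\lessapprox\eps^2+v^{1+\gamma}$. For any other edge $N(d_P)\lessapprox v$. Then $\int w_1d_P^2\lessapprox v^{(n+2p)/(n+1)}$ by \eqref{eq:interp}, and we use \eqref{eq:simon} again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loj}]
The functions $\psi$ of the different components add up to $1$ outside a negligible set. By Proposition~\ref{prop:annulus}, it suffices to show for each component that
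\[
\int\psi\varphi_0=\#\cC+O(v^{1+c})
\]
for some $c>0$. For each edge, and a small fixed $\lambda$, put
\[
G_e=\eta(|\bx_e|/\lambda)\int_0^1t^{d-1}\varphi_0\big(\bx-(1-t)\bx_e\big)\rd t,\qquad\varphi_e=d\,G_e+\bx_e\cdot DG_e.
\]
These are smooth functions of $|\bx_e|^2$ and $|\bx|^2$. We have $\varphi_e=\varphi_0$ near the axis, and $\int_{P_\pm}\varphi_e=0$ by the divergence theorem. By \eqref{eq:divd},
\[
\dv(G_e\bx_e)=\varphi_e+O\big(|\bx_e^\perp|^2+|\bx^\perp|^2\big).
\]
The support of $G_e\nabla w_e$ is negligible. So \eqref{eq:var} with $X=w_eG_e\bx_e$, together with Propositions~\ref{prop:H} and~\ref{prop:final}, gives $\int w_e\varphi_e=O(v^{1+c})$.

The function $\varphi=\psi\varphi_0-\sum_ew_e\varphi_e$ vanishes near all axes, so up to a negligible set it is supported on regular sheets. Near $P_a$ it is locally a function of $|\bx|$ and at most one $|\bx_e|$, for an edge $e$ at $a$. Its normal derivative along $P_a$ therefore vanishes, and $\varphi(x+iu)=\varphi(x)+O(|u|^2)$. By Lemmas~\ref{lem:sheet}(2) and~\ref{lem:regular},
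\[
\int\varphi=\sum_{a\in\cC}\int_{P_a}\varphi(\cdot,\theta_0)+O(\eps^2)=\#\cC+O(v^{1+c}).\qedhere
\]
\end{proof}

\subsection{Convergence of the rescaled flow}\label{sec:converge}
\begin{proof}[Proof of Theorem~\ref{thm:main} in $\CC^n$]
The function $f(\tau)=F(M_\tau)-q$ decreases to zero. If it vanishes at some time, then $\mu_{M_\tau}$ is constant from then on, by \eqref{eq:evol}. So assume $f>0$.

Suppose that $\tau$ is large and $\dist_\rho(\mu_{M_\tau},\mu_\cP)<\delta$. Then $\|\bV\|\geq cf|\log f|^2$. This is clear if $\|\bV\|\geq\sqrt f$, and otherwise it follows from Theorem~\ref{thm:loj}. Hence
\[
-\frac{\rd}{\rd\tau}\frac1{|\log f|}=\frac{\|\bV\|^2}{f|\log f|^2}\geq c\|\bV\|.
\]
By \eqref{eq:evol}, as long as the distance to $\mu_\cP$ stays below $\delta$ on $[\tau_1,\tau_2]$,
\[
\dist_\rho(\mu_{M_{\tau_1}},\mu_{M_{\tau_2}})\leq C|\log f(\tau_1)|^{-1}.
\]
Starting from a late time of the given sequence, we see that the distance never reaches $\delta$. Letting $\tau_2\to\infty$ along that sequence gives $\dist_\rho(\mu_{M_\tau},\mu_\cP)\leq C|\log f(\tau)|^{-1}$. Finally $f'\leq-cf^2$, so $f\leq C/\tau$.
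\end{proof}

\section{Compact ambient spaces}\label{sec:compact}

It remains to prove Theorem~\ref{thm:main} in a compact Calabi--Yau manifold. Take Darboux coordinates centred at $\bx_T$ in which the metric, the complex structure and $\Omega$ are standard at the origin, and rescale in these coordinates. For large $\tau$, the part of $M_\tau$ in $B_{2\tau}$ is Lagrangian for the standard symplectic form. On this ball the rescaled Calabi--Yau structure differs from the Euclidean one by at most $\delta_\tau=e^{-\tau/3}$ in $C^1$.

We keep the true Lagrangian angle $\theta$, and \emph{define} $\bH=i\nabla\theta$ and $\bV=\bH+\bx^\perp/2$ using the Euclidean structure. The true mean curvature is then $\bH+O(\delta_\tau|\bH|)$. The bounds \eqref{eq:bounds} hold by the maximum principle and the monotonicity formula. Besides these bounds, the Lagrangian condition and Stokes' theorem, the proof of Theorem~\ref{thm:loj} used only the following three facts.

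\begin{enumerate}
\item The first variation formula \eqref{eq:var}, which implies the weak forms of \eqref{eq:linear} and \eqref{eq:theta}. It now holds up to an error bounded by
\[
C\delta_\tau\int\big(|\nabla X|+(1+|\bH|)|X|\big).
\]
\item The identity $\Omega|_M=e^{i\theta}\rd A$, which now holds up to $O(\delta_\tau)$.
\item The inequality \eqref{eq:MS}. By an isometric embedding of the ambient manifold in a Euclidean space, it holds with $|\bH|+1$ in place of $|\bH|$. This suffices wherever we used it.
\end{enumerate}

Define $\|\bV\|$ and $\mu_{M_\tau}$ using the part of $M_\tau$ in $B_\tau$, and set
\[
v^2=\|\bV\|^2+e^{-\tau/15},\qquad\text{so that }\delta_\tau\leq v^{10}.
\]
This inequality persists when $v$ is enlarged. In the global integrals of Section~\ref{sec:angle} we multiply $\rho$ by the square of a cutoff supported in $B_\tau$ and equal to $1$ on $B_{\tau/2}$. By the Gaussian decay, its derivative produces errors smaller than any power of $\delta_\tau$.

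For every test field that we used, the integral in (1) is $O(v^{-3})$, since $m_j\geq v$ and $s,S\gtrsim\sqrt v$. The resulting inequalities were multiplied by at most $v^{-2}$. All new errors are therefore $O(v^5)$, which is smaller than the errors already present. So the conclusion of Theorem~\ref{thm:loj} holds for $M_\tau$ with this $v$, when $\tau$ is large.

Let $\hat F(\tau)$ be the integral of $\eta(|\bx|/4\tau)^2\rho$ over $M_\tau$ with respect to the true rescaled area form. It differs from the Euclidean Gaussian area in $B_\tau$ by $O(\delta_\tau)$. The computation of \eqref{eq:evol}, with the errors above and $|\bH|\leq|\bV|+|\bx|/2$, gives
\[
\hat F'\leq-\tfrac12\|\bV\|^2+C\delta_\tau,\qquad\dist_\rho(\mu_{M_{\tau_1}},\mu_{M_{\tau_2}})\leq C\int_{\tau_1}^{\tau_2}(v+v^2)\,\rd\tau+C\delta_{\tau_1}.
\]
Hence $f=\hat F-q+e^{-\tau/15}$ decreases to zero, with $f'\leq-cv^2$. Whenever $\mu_{M_\tau}$ is close to $\mu_\cP$ and $v$ is small, we have $f\leq Cv|\log v|^{-2}$. The argument of Section~\ref{sec:converge} now applies with $v$ in place of $\|\bV\|$. This completes the proof of Theorem~\ref{thm:main}, and with it that of Theorem~\ref{thm:two}.

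\end{document}
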